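\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
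\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Tsch}{Tsch}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}

\title{Equidistribution of Tschirnhausen bundles of covers of $\PP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pushing forward the structure sheaf attaches a vector bundle of rank $d-1$ to
each degree $d$ cover of the projective line. For every $d$, and every finite
field of sufficiently large characteristic, we prove that the bundles attached
to $S_d$-covers equidistribute, with a power saving, as the genus grows. This is
the function field form of the Bhargava--Harron conjecture on shapes of rings of
integers. We deduce that complex Maroni loci are nonempty, irreducible, and of
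the expected codimension whenever that codimension is at most a constant times
the genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $d\geq 3$ and put $r=d-1$. A degree $d$ cover $\pi\colon C\to\PP^1$ by a
smooth curve of genus $g$ has a \emph{Tschirnhausen bundle}
\[
 (\pi_*\cO_C/\cO_{\PP^1})^\vee\cong\cO(\vec e)=\cO(e_1)\oplus\dots\oplus\cO(e_r),
 \qquad e_1\leq\dots\leq e_r,\quad \sum e_i=d+g-1.
\]
The $e_i$ are the \emph{scrollar invariants} of $\pi$. Vakil--Vemulapalli
\cite{VV} and Frengley--Vemulapalli \cite{FV5,FV6} determined which tuples occur
for $d\leq 6$. Behind this realization problem lies a quantitative one, which is
discussed in \cite[Section~8]{VV} and \cite[Section~1.3.2]{FV6}.

\begin{question}
How often does each $\vec e$ occur? Is the Tschirnhausen bundle of a random
cover distributed as a random vector bundle?
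\end{question}

Over a finite field the question has a precise form.

\begin{defn}
An \emph{$S_d$-cover} is a smooth degree $d$ cover of $\PP^1$ with geometric
monodromy group $S_d$. Let $N_g$ be the number of isomorphism classes of
$S_d$-covers of genus $g$ over $\FF_q$, and $N_g(\vec e)$ the number with
scrollar invariants $\vec e$. Let $\mu_g$ be the probability measure on
nondecreasing integer $r$-tuples with sum $d+g-1$ for which $\mu_g(\vec e)$ is
proportional to $1/|\Aut\cO(\vec e)|$.
\end{defn}

\begin{theorem}\label{thm:main}
For every $d\geq3$ there are constants $p_0$ and $\delta>0$ such that, if
$\FF_q$ has characteristic at least $p_0$, then
\[
 \sum_{\vec e}\left|\frac{N_g(\vec e)}{N_g}-\mu_g(\vec e)\right|\leq q^{-\delta g}
\]
for all sufficiently large $g$.
\end{theorem}

Here $q$ is fixed. For example, by the mass formula for vector bundles, the
proportion of $S_6$-covers with $e_1=\dots=e_5$ tends to
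$\prod_{i=1}^4(1-q^{-i})$ as $g\to\infty$ through multiples of $5$.

Bundles of rank $r$ up to twist form the set
$\PGL_r(\FF_q[t])\backslash\PGL_r(\FF_q((1/t)))/\PGL_r(\FF_q[[1/t]])$ of shapes
of lattices, and $\mu_g$ is Haar measure conditioned on the degree. Bhargava and
Harron \cite{BH} proved that the shapes of rings of integers of $S_d$-number
fields equidistribute for $d\leq5$, and conjectured this for all $d$.
Theorem~\ref{thm:main} proves the analogue of their conjecture over $\FF_q(t)$
in every degree, in large characteristic.

\subsection{Maroni loci}
Let $\cH_{d,g}$ be the stack of smooth connected degree $d$ genus $g$ covers of
a fixed $\PP^1$. It is smooth of dimension $b=2(d+g-1)$. The \emph{Maroni locus}
$\cM(\vec e)\subseteq\cH_{d,g}$ consists of the covers with scrollar invariants
$\vec e$. Its expected codimension is
\[
 u(\vec e)=h^1(\End\cO(\vec e))=\sum_{i<j}\max\{0,e_j-e_i-1\}.
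\]
As \cite[Section~1.3.2]{FV6} explains, a Maroni locus can be unexpectedly empty
or unexpectedly large. Neither happens until $u(\vec e)$ is proportional to $g$.

\begin{theorem}\label{thm:maroni}
For every $d\geq3$ there are constants $g_0$ and $\delta>0$ with the following
property. Let $g\geq g_0$, let $\sum e_i=d+g-1$, and suppose
$u(\vec e)\leq\delta g$. Then over $\CC$ the locus $\cM(\vec e)$ is nonempty and
irreducible of codimension $u(\vec e)$.
\end{theorem}

\subsection{Main ideas of the proof of Theorem~\ref{thm:main}}
We compare two neighboring splitting types by means of a complex $\cF$ of ``mean
zero'' on the stack of bundles. The task is to show that the pullback of $\cF$
to Hurwitz space has no compactly supported cohomology near the top degree.

Fix $m$ points of $\PP^1$, with $m$ a small multiple of $g$. We prove a
Lefschetz theorem: the cohomology in question comes from degenerate covers in
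which many branch points, with full monodromy, have collided at each of these
points. The proof uses Keel's theorem that $\psi$ classes are semiample in
positive characteristic. The same theorem lets us discard the limits whose
global monodromy drops, although these form a divisor.

At each collision, the limiting algebra varies in a positive-dimensional family
of lattices. The contribution of the collision is therefore an average of $\cF$
over Hecke modifications. A Grauert--M\"ulich argument shows that these
modifications are in general position, and each average then saves one
cohomological degree. The total saving of $m$ degrees outweighs the Betti
numbers when $q$ is large.

\subsection{Future directions}
We do not treat small characteristic, other base curves, or number fields, and
we have not optimized $\delta$. It would be interesting to replace $p\geq p_0$
by the conditions that $p>d$ and $q$ is large, and to find the largest $\delta$
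for which Theorem~\ref{thm:maroni} holds.

\subsection{History}
Equidistribution of shapes is due to Terr \cite{Terr} for cubic fields and to
Bhargava--Harron \cite{BH} for quartic and quintic fields. These proofs use the
parametrizations of rings of rank at most $5$. Landesman--Levy \cite{LL} found
the asymptotics of $N_g$ for all $d$ and large $q$; we use their work only for a
lower bound on $N_g$. In arbitrary degree, Ballico \cite{Ballico} showed that a
general cover has balanced scrollar invariants. Deopurkar--Patel proved that the
Maroni divisor is irreducible \cite{DP1}, and that every bundle is a
Tschirnhausen bundle after a large twist \cite{DP2}.

Section~\ref{sec:moving} adapts the Grauert--M\"ulich method; see
\cite{LLitt,LRT} for related uses of it. The strategy of combining a vanishing
range with Katz's Betti number bounds appears in work of Sawin \cite{Sawin}.

\subsection{Conventions}
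We write $G=S_d$. Implied constants, and the constant $C$ in bounds of the form
$C^b$, depend only on $d$ and may change from line to line. In
Sections~\ref{sec:moving}--\ref{sec:vanishing} we work over
$\Bbbk=\overline{\FF}_p$, with $p>d!$ sufficiently large in terms of $d$.
Complexes are constructible with $\Ql$-coefficients, functors are derived, and
Tate twists are omitted. For perverse sheaves see \cite{BBD,LO}.

For a finite flat cover $\pi$, let $V=V_\pi$ be the trace zero part of
$\pi_*\cO_C$. It is dual to the Tschirnhausen bundle. We write $\Bun$ for the
stack of rank $r$ bundles on $\PP^1$, and $\Tsch$ for the morphism
$\pi\mapsto V_\pi$.

\section{Moving the branch points}\label{sec:moving}

Fix a finite set $\Sigma\subseteq\PP^1$. Let $H$ be the reduced moduli space of
$S_d$-covers with exactly $\nu$ branch points outside $\Sigma$, all simple. We
call these the \emph{moving points}. The space $H$ is finite \'etale over the
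configuration space of the moving points, and it carries a universal cover.

Let $\rho$ be the standard $r$-dimensional representation of $G$. If
$\widetilde C$ is the Galois closure of a cover, then
$V=(\rho\otimes\cO_{\widetilde C})^G$. At a moving point $x$ with local
coordinate $z$, the inertia transposition has eigenspaces $\rho^\pm$ with
$\dim\rho^-=1$, and the completion of $V$ is
$\rho^+[[z]]\oplus z^{1/2}\rho^-[[z]]$. Let $\Pi_x$ be the projector onto the
second summand, and put
\[
 \cN=\{\varphi\in\End V:\tr(\varphi\Pi_x)\text{ vanishes at }x
 \text{ for every moving point }x\}.
\]
The completion of $\cN$ at $x$ is generated over $\Bbbk[[z]]$ by
\begin{equation}\label{eq:N}
 \End(\rho^+)\oplus z\End(\rho^-)\oplus z^{1/2}\Hom(\rho^+,\rho^-)
 \oplus z^{-1/2}\Hom(\rho^-,\rho^+).
\end{equation}
Call the cover \emph{$h$-free} if $H^0(\cN(h))=0$. Our goal in this section is
the following estimate.

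\begin{proposition}\label{prop:free}
There is $\epsilon_0=\epsilon_0(d)>0$ such that, if $1\leq h\leq\epsilon_0\nu$
and $|\Sigma|\leq h$, then every cover outside a closed subset of $H$ of
codimension greater than $h$ is $h$-free and has $e_r-e_1\leq3rh$.
\end{proposition}

We first explain how freeness is used.

\begin{lemma}\label{lem:KS}
Let $A$ be an effective divisor of degree at most $h$ avoiding the moving points
of an $h$-free cover. Varying the moving points, with the cover held fixed along
$A$, induces every first-order deformation of $V$ together with a trivialization
of $V|_A$.
\end{lemma}
\begin{proof}
These deformations form $H^1(\End V(-A))$. To first order
$(z-t)^{1/2}=z^{1/2}(1-t/2z)$, so moving $x$ gives the class of the principal
part $-\Pi_x/2z$. By Serre duality the annihilator of these classes is
$H^0(\cN\otimes\Omega^1_{\PP^1}(A))$, which is zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:free}}
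Both conclusions are open conditions. It suffices to prove them at a general
point of an irreducible subvariety $Z\subseteq H$ of codimension at most $h$.

\begin{lemma}\label{lem:GM}
At a general point of $Z$, let $E$ be $V$ or $\cN$. Let $W\subseteq E$ be a step
of the Harder--Narasimhan filtration such that each summand of $W$ exceeds each
summand of $E/W$ in degree by more than $3h$. If $\deg W\geq-O(\nu)$, then $W$
is the saturated subbundle defined by a subrepresentation of $\rho$,
respectively $\End\rho$.
\end{lemma}
\begin{proof}
Shrink $Z$ so that it is smooth and $E$ has constant splitting type. Then $W$
extends to a subbundle over $Z\times\PP^1$. The $G$-torsor gives $E$ a
connection on $Z\times\PP^1$. It has logarithmic poles along the divisor $B$
formed by $\Sigma$ and the moving points; for $\cN$ this follows from
\eqref{eq:N}. On the fiber over $y\in Z$, the logarithmic tangent bundle is an
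extension
\[
 0\to T_{\PP^1}(-B)\to\mathcal T\to T_yZ\otimes\cO\to0 .
\]
Its connecting map $T_yZ\to H^1(T_{\PP^1}(-B))$ is the Kodaira--Spencer map of
the pointed line. The cokernel has dimension at most $\codim Z+|\Sigma|\leq2h$.

The second fundamental form maps $\mathcal T$ to $\Hom(W,E/W)$, a sum of bundles
$\cO(-a)$ with $a>3h$. Suppose that one component is nonzero on $T_{\PP^1}(-B)$.
Then $H^1(T_{\PP^1}(-B))\to H^1(\cO(-a))$ is surjective and kills the image of
$T_yZ$. This gives $a-1\leq2h$, a contradiction. So $W$ is horizontal on
$\PP^1$.

The generic fiber of $W$ defines a $G$-equivariant map $\phi$ from
$\widetilde C$ to a Grassmannian of subspaces of $\rho$ or $\End\rho$. The
pullback of $E$ to $\widetilde C$ lies in the trivial bundle twisted by the
pullback of $B$. Hence the Pl\"ucker degree of $\phi$ is at most
$|G|(r^2\deg B-\deg W)=O(\nu)$. Since $W$ is horizontal, $\phi$ factors through
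Frobenius.

A transposition $\tau$ fixes at least $\nu$ points of $\widetilde C$, and its
fixed locus in Pl\"ucker space is cut out by quadrics. If the image of $\phi$ is
not in this locus, one such quadric pulls back to a divisor containing these
points with multiplicity at least $p$. Then $p\nu\leq2\deg\phi$, which is
impossible for large $p$. So $\phi$ takes values in $G$-stable subspaces. There
are finitely many of these, as $\rho$ and $\End\rho$ are multiplicity free.
Therefore $\phi$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
If $e_r-e_1>3rh$, then $V$ has a proper nonzero subbundle as in
Lemma~\ref{lem:GM}, contradicting the irreducibility of $\rho$.

Suppose $H^0(\cN(h))\neq0$. List the summands of $\cN$ by decreasing degree, and
let $W$ be their sum up to the first gap greater than $3h$, or all of $\cN$ if
there is no such gap. Then $\deg W\geq-O(h)$, so $W$ comes from a nonzero
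subrepresentation $U\subseteq\End\rho$. Now $-\deg W$ is the sum of the local
exponents of $W$. Each point of $\Sigma$ contributes at least $-r^2$. By
\eqref{eq:N}, a moving point contributes
\[
 \alpha+\tfrac12\dim U^--\dim\bigl(U\cap\Hom(\rho^-,\rho^+)\bigr),
\]
where $U^-$ is the $(-1)$-eigenspace of inertia, and $\alpha$ is $1$ if $U$
projects nontrivially to $\End(\rho^-)$ and $0$ otherwise.

Every irreducible summand of $\End\rho$ is symmetric or alternating, so $U$ is
stable under transposition of matrices. This exchanges $\Hom(\rho^-,\rho^+)$ and
$\Hom(\rho^+,\rho^-)$, so the contribution is at least $\alpha$. The projectors
attached to the transpositions in $G$ are conjugate and span the symmetric
matrices. Thus $\alpha=1$ unless $U=\wedge^2\rho$. In that case the contribution
is $(r-1)/2$. Hence $\deg W\leq-\nu/2+r^2h$, a contradiction for small
$\epsilon_0$.
\end{proof}

\section{Averaging over Hecke modifications}\label{sec:hecke}

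Suppose $e_r-e_1\geq2$. Let $\vec e\,'$ be obtained from $\vec e$ by replacing
$(e_1,e_r)$ with $(e_1+1,e_r-1)$ and reordering. Scaling the class of an
extension
\[
 0\to\cO(-e_r)\to\cO(-e_r+1)\oplus\cO(-e_1-1)\to\cO(-e_1)\to0
\]
gives a morphism $\gamma\colon\AA^1\to\Bun$ over $\FF_p$, with
$\gamma(0)\cong\cO(\vec e)^\vee$ and $\gamma(t)\cong\cO(\vec e\,')^\vee$ for
$t\neq0$. Let $\cL$ be the Artin--Schreier sheaf of a nontrivial additive
character, and put
\[
 \cF=\gamma_!\cL,\qquad c=2(r^2+u(\vec e)).
\]
We have $\dim\Aut\cO(\vec e)=r^2+u(\vec e)$ and $u(\vec e\,')<u(\vec e)$. So the
fibers of $\gamma$ have dimension at most $c/2$, and $\cF$ lies in degrees at
most $c$.

Each component of $\Bun$ is smooth and has a dense open point with connected
stabilizer, so lisse sheaves on it are constant. Since $H^*(\AA^1,\cL^\vee)=0$,
adjunction gives the mean zero property:
\begin{equation}\label{eq:meanzero}
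 \Hom(\cF,Q)=0\quad\text{whenever $Q$ has lisse cohomology sheaves.}
\end{equation}

Say that a complex $F$ on a smooth stack has \emph{level at most $a$} if
$\codim\supp\cH^i(F)\geq i-a$ for all $i$. This is the perverse $t$-structure,
shifted so that smooth pullback is exact. In this section ``perverse'' refers to
this normalization.

Fix distinct points $x_1,\dots,x_m$ with local coordinates $z$, and integers
$k_1,\dots,k_m\geq1$. Let $\cB_j$ be the stack of rank $r$ bundles trivialized
along $k_1x_1+\dots+k_jx_j$. For each $j$, let $W_j$ be a smooth connected
variety with a quasi-finite map to the variety of lattices between
$z^{k_j}\Bbbk[[z]]^r$ and $\Bbbk[[z]]^r$. Let $\cG_j$ be a lisse sheaf on $W_j$.
Passing to the subsheaf given by a lattice at each $x_j$ defines a morphism
$\alpha\colon\cB_m\times\prod W_j\to\Bun$.

\begin{proposition}\label{prop:mixing}
The complex $\pr_!(\alpha^*\cF\otimes(\cG_1\boxtimes\dots\boxtimes\cG_m))$ on
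$\cB_m$ has level at most
\[
 c+\sum_{j=1}^m\max\{0,\,2\dim W_j-1\}.
\]
\end{proposition}

The trivial bound has $2\dim W_j$ in the sum, so each positive-dimensional
family saves one degree.

\begin{proof}
Let $\alpha_j\colon\cB_j\times W_j\to\cB_{j-1}$ be modification at $x_j$. Its
restriction $\alpha_w\colon\cB_j\to\cB_{j-1}$ to any $w\in W_j$ is smooth and
surjective with connected fibers, since these are homogeneous under a conjugate
of $\mathrm{GL}_r(\Bbbk[[z]])$. Put $F_0=\cF$ and
$F_j=\pr_!(\alpha_j^*F_{j-1}\otimes\cG_j)$. The complex in the statement is
$F_m$. Each $F_j$ is extended by zero from a quasi-compact open substack. So its
top nonzero perverse cohomology sheaf has at least one simple quotient, and only
finitely many up to isomorphism.

Suppose $F_{j-1}$ has level at most $a$, and put $s=\dim W_j$. Then $F_j$ has
level at most $a+2s$. Assume that $s>0$ and that ${}^p\cH^{a+2s}(F_j)$ has a
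simple quotient $P$. We derive a contradiction.

By adjunction there is a nonzero, hence surjective, map
\[
 \alpha_j^*\,{}^p\cH^a(F_{j-1})\otimes\cG_j\to\pr^*P.
\]
Restricting to a general $w\in W_j$ shows that $P$ is a quotient of
$\alpha_w^*\,{}^p\cH^a(F_{j-1})$. By \cite[4.2.5 and 4.2.6],
$P\cong\alpha_w^*P'$ for a simple quotient $P'$ of ${}^p\cH^a(F_{j-1})$. There
are finitely many choices of $P'$ and infinitely many lattices. So for some $P'$
and two distinct lattices $w,w'$ of the same colength,
\begin{equation}\label{eq:invariance}
 \alpha_w^*P'\cong\alpha_{w'}^*P'.
\end{equation}

Apply to $P'[-a]$ the right adjoint of the functor $F_0\mapsto F_{j-1}$. We get
a complex $Q$ on $\Bun$ with $\Hom(\cF,Q)\neq0$. Let $\cB'$ be the stack of
bundles trivialized along $k_jx_j$ only, with modification maps
$\beta_w,\beta_{w'}\colon\cB'\to\Bun$. Modifications at different points
commute, so \eqref{eq:invariance} and smooth base change give
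$\beta_w^*Q\cong\beta_{w'}^*Q$.

Let $Z$ be the closed nowhere dense subset of $\Bun$ on which $Q$ fails to be
lisse. Then $\beta_w^{-1}Z=\beta_{w'}^{-1}Z$. In other words, $Z$ is stable
under all Hecke modifications at $x_j$ of type $\lambda$, where $\lambda$ is the
relative position of $w$ and $w'$. This coweight is nonzero and has sum zero, so
it dominates $(1,0,\dots,0,-1)$. As $Z$ is closed, it is stable under
modifications of the latter type too. A sequence of these turns any bundle into
the balanced bundle, which is the open point. Thus $Z$ is empty, contradicting
\eqref{eq:meanzero}.
\end{proof}

\section{A Lefschetz theorem for Hurwitz spaces}\label{sec:lefschetz}

Fix $m\geq1$ and an effective divisor $\Delta$ on $\PP^1$ of degree at most
$2m$, with support $\Sigma$. Put $n=b-\deg\Delta$. From now on $H$ is the
reduced space of $S_d$-covers with branch divisor $D+\Delta$, where $D$ is
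reduced and disjoint from $\Sigma$. Let $\Hb$ be the normalization in $H$ of the
space $\PP^n$ of divisors $D$, and let $j\colon H\to\Hb$ be the inclusion.

Another normal compactification of $H$ is given by admissible $G$-covers of
rational trees with a degree one map to $\PP^1$ \cite{ACV}. By Stein
factorization, a point $y\in\Hb$ is a connected component of a fiber of this
compactification over $\PP^n$. It therefore determines:
\begin{itemize}
\item a divisor $D_y\in\PP^n$;
\item the \emph{main cover} $C_y\to\PP^1$, the smooth and possibly disconnected
degree $d$ cover of the component of the tree that maps onto $\PP^1$;
\item for each $x\in\PP^1$, a \emph{local group} $G_{y,x}\subseteq G$ up to
conjugacy, the stabilizer of a connected component of the fiber of the
admissible $G$-cover over $x$.
\end{itemize}
The local group is generated by the monodromy of the branch points that have
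collided at $x$.

\begin{defn}
Fix distinct points $x_1,\dots,x_m\notin\Sigma$, called \emph{sites}. Let
$\Lambda\subseteq\Hb$ be the set of $y$ such that, at every site $x$, the
divisor $D_y$ has multiplicity at least $3d^2$ and $G_{y,x}=G$. Let
$B\subseteq\Hb$ be the set of $y$ for which $C_y$ is not an $S_d$-cover.
\end{defn}

We will see that both sets are closed. Write $\iota\colon\Lambda\to\Hb$ for the
inclusion. This section is devoted to the following statement, in which the
coefficients are arbitrary.

\begin{proposition}\label{prop:lefschetz}
There is a constant $C_0=C_0(d)$ with the following property. Let $K$ be the
extension by zero to $\Hb$ of a complex on $H$ in degrees at most $c$, and put
$K'=\iota_*\iota^!K$. Then:
\begin{enumerate}
\item $H^i(\Hb,K')\cong H^i(\Hb,K)$ for $i>n+c+C_0m$;
\item $H^i_c(Z,K')=0$ for $Z\subseteq\Hb$ locally closed and
$i>n+\dim Z+c+C_0m$;
\item $H^i(B,K')=0$ for $i>3n/2+c+C_0m$.
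\end{enumerate}
\end{proposition}

\subsection{Semiample line bundles}
\begin{theorem}[{Keel \cite[Theorem~0.4]{Keel}}]\label{thm:keel}
In positive characteristic, the cotangent line bundle $\psi$ at a marking is
semiample on the moduli space of stable pointed curves. It has positive degree
on every complete curve that meets the locus of smooth curves.
\end{theorem}

Apply the second assertion to the factor of a boundary stratum that carries the
marking. We obtain the following consequence.
\begin{itemize}
\item[$(*)$] Suppose $\psi$ has degree zero on a family of stable curves over a
complete irreducible curve. Then the normalization of the generic component
through the marking, with its special points, has constant moduli. In particular
this component never degenerates.
\end{itemize}

Choose the coordinate so that $0,1,\infty$ avoid $\Sigma$ and the sites. Extend
the sites to a list $x_1,x_2,\dots$ of more than $n+|\Sigma|$ points outside
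$\Sigma\cup\{0,1,\infty\}$. Add $0,1,\infty$ and all the $x_i$ as markings on
the rational trees. Let $M$ be a normal projective scheme of pure dimension $n$,
finite and surjective over the resulting stack of admissible covers, such that
the points above these markings are sections over $M$. The preimage $M^\circ$ of
$H$ is finite over $H$.

For a proper subgroup $J\subsetneq G$, let $C_J\to M\times\PP^1$ be the quotient
of the admissible cover by $J$. Let $\xi$ be one of its sections above some
$x_i$. Stabilize the map $C_J\to\PP^1$, keeping as markings only $\xi$ and the
sections above $0,1,\infty$. Every noncontracted component has special points
above $0$, $1$ and $\infty$, so the source is a stable pointed curve. Let
$\psi_\xi$ be its cotangent line at $\xi$. The derivative of the stabilized map
at $\xi$ is a section $s_\xi\in H^0(M,\psi_\xi)$.

\begin{lemma}\label{lem:psi}
The line bundle $\psi_\xi$ is semiample, and has positive degree on every
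complete curve that meets $M^\circ$. The sections $s_\xi$, for all proper $J$
and all $\xi$ above $x_i$, vanish simultaneously exactly where the local group
at $x_i$ is $G$.
\end{lemma}
\begin{proof}
Semiampleness follows from Theorem~\ref{thm:keel}. Suppose $\psi_\xi$ has degree
zero on a curve meeting $M^\circ$. By $(*)$, the smooth connected curve $C_J$
and its set-theoretic fibers above $0,1,\infty$ are constant along this curve.
These data determine $C_J\to\PP^1$ up to finitely many choices. Transpositions
act nontrivially on $G/J$, so $D$ is constant. This is impossible, as $M^\circ$
is quasi-finite over $\PP^n$.

The section $s_\xi$ is nonzero exactly when the stabilized map is \'etale at
$\xi$. This says that the connected component of the fiber containing $\xi$ has
local degree one, that is, the local group fixes the corresponding point of
$G/J$. The only subgroup with no fixed point on any of the sets $G/J$ is $G$.
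\end{proof}

\subsection{Limits with smaller monodromy}
Let $\widetilde B_J$ be the reduced scheme of pairs $(\mu,\sigma)$, where
$\mu\in M$ and $\sigma$ is a component of $C_{J,\mu}$ of degree one over
$\PP^1$. Equivalently, $\sigma$ is a section over $\{\mu\}\times\PP^1$ of the
Stein factorization of $C_J\to M\times\PP^1$. Sections of a finite morphism
extend over a normal base, so $\widetilde B_J$ is finite over $M$. The images of
the $\widetilde B_J$ together form the preimage of $B$.

\begin{lemma}\label{lem:contract}
The scheme $\widetilde B_J$ has a finite partition into locally closed subsets
$T$ with the following property. There is a morphism $\kappa$ from $M$ to a
projective scheme, quasi-finite on $M^\circ$, such that $T$ maps
homeomorphically onto $\kappa^{-1}(Y)$ for a locally closed set $Y$ of dimension
at most $n/2+|\Sigma|$.
\end{lemma}
\begin{proof}
Let $S=S(\mu,\sigma)$ be the set of $x\in\PP^1$ at which the connected component
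of the fiber meeting $\sigma$ has local degree greater than one. A point of $S$
lies in $\Sigma$ or is a multiple point of $D$, so $|S|\leq n/2+|\Sigma|$.

In a one-parameter family in $\widetilde B_J$, the special set $S$ is the limit
of the generic one. Indeed, local degree cannot drop under specialization.
Conversely, suppose $x$ is not in the limit. Near $x$, the generic $\sigma$ and
the degree one trees attached to it meet no other component. A family of nodal
curves is normal at the nodes that are smoothed. So their closure is a connected
component of the total space near $x$, and it has degree one.

Partition $\widetilde B_J$ according to the first $x_i\notin S$ and the unique
section $\xi$ above $x_i$ that lies on $\sigma$ after stabilization. Let $T$ be
one part. Since $\xi$ determines $\sigma$, we may regard $T$ as a locally closed
subset of $M$. Let $\kappa$ be the morphism with connected fibers defined by
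$\psi_\xi$. It is quasi-finite on $M^\circ$ by Lemma~\ref{lem:psi}.

By the previous paragraphs, the subset of $T$ with a given $S$ is complete. On
it $s_\xi$ trivializes $\psi_\xi$, so $\kappa$ contracts its connected
components. Conversely, let $\Gamma$ be an irreducible curve that meets $T$ and
is contracted by $\kappa$. By $(*)$, the component through $\xi$ has degree one
all along $\Gamma$, and its set of special points $S\cup\{x_i,0,1,\infty\}$ is
constant. Hence $S$ is constant and $\Gamma\subseteq T$. Thus $T$ is a union of
fibers of $\kappa$, finitely many for each $S$. Take $Y=\kappa(T)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lefschetz}}
Here $\pD^{\leq a}$ has its usual meaning: $\dim\supp\cH^i\leq a-i$ for all $i$.
For $F\in\pD^{\leq a}$ and $Y$ locally closed, the hypercohomology spectral
sequence gives
\begin{equation}\label{eq:perv}
 H^i_c(Y,F)=0\qquad\text{for }i>a+\dim Y.
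\end{equation}
By the trace map, $K$ is a direct summand of the pushforward of its pullback to
$M$. Moreover $\iota^!$ commutes with proper pushforward. So we may work on $M$,
with the same notation.

The multiplicity conditions defining $\Lambda$ are linear equations on $\PP^n$.
By Lemma~\ref{lem:psi}, $\Lambda$ is therefore the common zero locus of $O(m)$
sections of semiample line bundles, each positive on all complete curves meeting
$M^\circ$. Let $U$ be the locus on which a nonempty subset of these sections are
all nonzero. The tensor product of the corresponding bundles defines a proper
morphism from $U$ to an affine scheme $U'$, quasi-finite on $U\cap M^\circ$.

Let $\kappa\colon M\to N$ be any morphism to a projective scheme. The map
$U\to N\times U'$ is proper, and quasi-finite on the locus where $K$ is nonzero.
So it pushes $K$ into $\pD^{\leq n+c}$. The projection to $N$ is affine, so
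$(\kappa|_U)_*K\in\pD^{\leq n+c}$ by Artin vanishing \cite[4.1.1]{BBD}. The
\v Cech complex of this cover of $M\setminus\Lambda$ now gives
\[
 (\kappa|_{M\setminus\Lambda})_*K\in\pD^{\leq n+c+O(m)}.
\]
Taking $N$ to be a point proves (1). If $\kappa$ is quasi-finite on $M^\circ$,
then also $\kappa_*K\in\pD^{\leq n+c}$, and hence
\begin{equation}\label{eq:Kprime}
 \kappa_*K'\in\pD^{\leq n+c+O(m)}.
\end{equation}
With $N=\Hb$, this and \eqref{eq:perv} prove (2).

By Lemma~\ref{lem:contract}, \eqref{eq:perv} and \eqref{eq:Kprime}, the bound in
(3) holds for each $\widetilde B_J$. The map
$f\colon\coprod_J\widetilde B_J\to B$ is finite and surjective, with fibers of
size $O(1)$. So the constant sheaf on $B$ has a resolution of length $O(1)$ by
the exterior powers $\wedge^if_*\Ql$ with $i\geq1$. These are summands of
pushforwards from fiber powers of $f$. The fiber powers are again disjoint
unions of schemes $\widetilde B_J$, because a product of sets $G/J$ is a
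disjoint union of such sets. This proves (3). \qed

\section{The vanishing theorem}\label{sec:vanishing}

We keep the notation of Section~\ref{sec:lefschetz}, and take $\cF$ and $c$ as
in Section~\ref{sec:hecke}. The three preceding sections combine to give the
following theorem.

\begin{theorem}\label{thm:vanishing}
There is $\epsilon=\epsilon(d)>0$ such that, if $1\leq m\leq\epsilon b$ and
$\deg\Delta\leq2m$, then
\[
 H^i_c(H,\Tsch^*\cF)=0\qquad\text{for }i>2n+c-m.
\]
\end{theorem}

\subsection{Local models}
To extend $\Tsch$, we use the stack $\cA$ of all finite flat degree $d$ covers
of $\PP^1$ with discriminant divisor $D+\Delta$, for $D\in\PP^n$; compare
\cite{Deo}. It is of finite type, since $V$ has fixed degree and no positive
summand. It is also proper. Indeed, over a discrete valuation ring, Abhyankar's
lemma and purity extend a cover, after base change, to one that is \'etale away
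from the closure of the discriminant. The algebra then has a unique reflexive
extension across the remaining closed points, and this is locally free.

Let $X$ be the normalization of the closure of $H$ in $\Hb\times\cA$. The map
$X\to\Hb$ is proper and is an isomorphism over $H$, and $\Tsch$ extends to $X$.

Let $y\in\Lambda\setminus B$. A \emph{cluster} of $y$ is a site, a point of
$\Sigma$, or a multiple point of $D_y$. Let $k_x$ be the multiplicity of $D_y$
at a cluster $x$. The other $\nu=n-\sum k_x$ points of $D_y$ are simple branch
points of $C_y$; we take them as its moving points. Let $E_x$ be the completion
at $x$ of the algebra of $C_y$. Let $R_x$ be the completed local ring, at
$k_x\cdot x$, of the space of divisors of degree $k_x$.

\begin{lemma}\label{lem:product}
\'Etale locally on $\Hb$ near $y$, there is a decomposition
$X\cong\AA^\nu\times\prod_xX_x$, where $x$ runs over the clusters and $\AA^\nu$
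records the moving points. It has the following properties.
\begin{enumerate}
\item $X_x$ is normal of dimension $k_x$. The open set $H$ is defined by smooth
dense open sets $X_x^\circ$, and $\Lambda$ is defined by closed sets
$\Lambda_x\subseteq X_x$ for the sites $x$.
\item The fiber over $y$ is $\prod Y_x$, where $Y_x\subseteq X_x$ is connected
and projective, and is finite over the variety of subalgebras of $E_x$ with the
discriminant of $D_y+\Delta$ at $x$. The covers in this fiber are obtained from
$C_y$ by passing to these subalgebras.
\item As $y$ varies, only finitely many models $(E_x,X_x,X_x^\circ,\Lambda_x)$
occur at each site, up to isomorphism of the completions along $Y_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Complete $\cA$ along the locus of covers with discriminant $D_y+\Delta$ and
normalization $C_y$. \'Etale covers deform uniquely and $C_y$ has no
automorphisms. So a point of this completion, with values in a ring $S$, is a
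choice at each branch point $x$ of an $S[[z]]$-lattice in
$E_x\otimes_{\Bbbk[[z]]}S((z))$. Each lattice must be a subalgebra with the
prescribed discriminant, and there is no relation between the choices. The
completion is therefore a product of closed formal subschemes of affine
Grassmannians. The factor at a moving point is a formal disc. The factor at a
cluster is projective over $R_x$, and is algebraic by Grothendieck's existence
theorem.

The conditions defining $H$ are imposed separately on each factor. The point $y$
selects a connected component of the resulting open set, hence a component
$X_x^\circ$ in each factor. Let $X_x$ be the normalization of its closure. It is
irreducible and proper over $R_x$, so its closed fiber $Y_x$ is connected. The
multiplicity and the local group at a site can be computed from any
one-parameter smoothing in $H$, using only the cover near that site. This gives
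the sets $\Lambda_x$. There are finitely many choices of $k_x$, of the tame
algebra $E_x$, and of the component, which gives (3).

Finally, each factor is the completion of a slice of the finite type space $X$.
By Artin approximation \cite{Artin} on $\PP^n$, the decomposition and the open
and closed subsets in (1) descend to an \'etale neighborhood, unchanged to first
order along the closed fiber.
\end{proof}

\begin{lemma}\label{lem:nonrigid}
If $x$ is a site, then $Y_x$ has no isolated point.
\end{lemma}
\begin{proof}
As $Y_x$ is connected, it suffices to find a positive-dimensional fiber of the
proper map $X_x\to\Spec R_x$.

The admissible covers of the tree over $x$ that occur in $y$ fill out a
connected component of a space of admissible covers. That space is smooth and
proper over $\ZZ[1/d!]$, with relative normal crossings boundary \cite{ACV}. So
its components and boundary strata may be described as over $\CC$. Our component
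corresponds to the braid orbit of a tuple of $k_x\geq3d^2$ transpositions that
generate $G$.

We use the standard moves of Conway and Parker; see \cite[Appendix]{FrV}. Some
transposition $\tau$ occurs at least seven times. Move seven copies to the end.
The first $k_x-6$ entries then still generate $G$. Braid moves carry a pair
$(\tau,\tau)$ past other entries without change, and can conjugate the pair by
any other entry. Thus we may arrange that the tuple ends with
\[
 (12),(12),\ (13),(13),\ (23),(23).
\]

Hence $y$ contains an admissible cover whose tree has a component with exactly
four nodes, three of which lead to tails carrying these pairs. Smooth every node
of the tree except those three. We obtain covers with three ordinary nodes,
which join three sheets in pairs. As the fourth node forms again, these collide
along $z=ta_1,ta_2,ta_3$ with $t\to0$. The ratio $(a_1-a_2):(a_1-a_3)$ is the
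cross-ratio of the four nodes, and can be varied while the limiting branch
divisor stays fixed. On the three sheets, the limiting algebra consists of the
triples $(f_1,f_2,f_3)$ with
\[
 f_1(0)=f_2(0)=f_3(0),\qquad
 (a_1-a_2)f_1'(0)+(a_3-a_1)f_2'(0)+(a_2-a_3)f_3'(0)=0.
\]
This algebra determines the ratio, so we have found the required fiber.
\end{proof}

For a site $x$, let $j_x\colon X_x^\circ\to X_x$ and
$\iota_x\colon\Lambda_x\to X_x$ be the inclusions. Note that
$Y_x\subseteq\Lambda_x$. Put $\omega_x=(\iota_x^!j_{x!}\Ql)|_{Y_x}$. By Artin
approximation, this depends only on the completed model.

\begin{lemma}\label{lem:omega}
Stratify $Y_x$ by smooth connected varieties on which $\omega_x$ has lisse
cohomology. If $\cH^a(\omega_x)$ is nonzero on a stratum $W$, then
$a+\max\{0,2\dim W-1\}\leq2k_x-1$.
\end{lemma}
\begin{proof}
The complex $\iota_x^!j_{x!}\Ql[2k_x]$ is Verdier dual to
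$Q=\iota_x^*j_{x*}\Ql$, which lies in nonnegative degrees. So does the
$!$-restriction of $Q$ to $W$. Duality on $W$ gives $a+2\dim W\leq2k_x$, which
suffices if $\dim W>0$.

If $W$ is a point, the stalk of $\cH^{2k_x}(\omega_x)$ is dual to the space of
sections of $\cH^0(Q)$ supported at $W$. Since $X_x$ is normal, $\cH^0(Q)$ is
the constant sheaf on $\Lambda_x$. By Lemma~\ref{lem:nonrigid}, it has no
nonzero section supported at $W$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}
Apply Proposition~\ref{prop:lefschetz} to $K=j_!\Tsch^*\cF$. Put $h=(C_0+2)m$,
taking $C_0$ to be an integer. Choose $\epsilon$ so small that $h\leq n/2$ and
$3h\leq\epsilon_0(n-2h)$.

Let $Z$ be the closure in $\Lambda\setminus B$ of the set of $y$ for which
either $\sum k_x>2h$ or $C_y$ is not $3h$-free. The first condition has
codimension greater than $h$ in $\PP^n$. If it fails, there are at most $3h$
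clusters. After fixing them and their multiplicities,
Proposition~\ref{prop:free} shows that the second condition has codimension
greater than $3h$. Thus $\dim Z\leq n-h$. By Proposition~\ref{prop:lefschetz},
it remains to prove that on $U=\Lambda\setminus(B\cup Z)$ we have
\begin{equation}\label{eq:goal}
 i+2\dim\supp\cH^i(K'|_U)\leq2n+c-m\qquad\text{for all }i.
\end{equation}

Let $y\in U$, and let $A$ be the part of $D_y+\Delta$ supported at the clusters.
Then $\deg A\leq3h$. Every bundle in the fiber $\prod Y_x$ lies between $V(-A)$
and $V$, where $V$ is the bundle of $C_y$. Modification by a fixed lattice is a
smooth morphism to $\Bun$. So Lemma~\ref{lem:KS} shows that
\[
 \AA^\nu\times\prod X_x\longrightarrow\Bun\times\prod X_x
\]
is surjective on tangent spaces relative to $\prod X_x$, at every point of the
fiber. Both sides are smooth over $\prod X_x$, so the map is smooth there.

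Smooth base change, the K\"unneth formula and proper base change now compute the
stalk $K'_y$. A cluster that is not a site contributes the factor
$(j_{x!}\Ql)|_{Y_x}$. This is zero if $k_x>0$, and $X_x$ is a point if $k_x=0$.
So $K'_y=0$ unless $k_x=0$ away from the sites, and in that case
\[
 K'_y=R\Gamma\Bigl(\prod_{i=1}^mY_{x_i},\
 \Tsch^*\cF\otimes(\omega_{x_1}\boxtimes\dots\boxtimes\omega_{x_m})\Bigr).
\]

Fix one of the finitely many choices of models at the sites, and bases of the
trace zero parts of the $E_{x_i}$. Let $H'$ be the space of the corresponding
$3h$-free main covers, with identifications of their completions with the
$E_{x_i}$. It is \'etale over the configuration space of the $\nu$ moving
points. Define $\cB_m$ as in Section~\ref{sec:hecke}, with $k_i=k_{x_i}$. The
map $H'\to\cB_m$ is smooth by Lemma~\ref{lem:KS}. The stalks above are stalks of
the pullback to $H'$ of
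\[
 R=\pr_!\bigl(\alpha^*\cF\otimes(\omega_{x_1}\boxtimes\dots\boxtimes\omega_{x_m})\bigr),
 \qquad \pr\colon\cB_m\times\prod Y_{x_i}\to\cB_m.
\]
Filter each $\omega_{x_i}$ by strata and by cohomological degree. By
Proposition~\ref{prop:mixing} and Lemma~\ref{lem:omega}, $R$ has level at most
\[
 a=c+\sum_i(2k_i-1)=c+2(n-\nu)-m.
\]
The same holds for its pullback to $H'$. There the support of $\cH^i$ has
dimension at most $\nu-\max\{0,i-a\}$, so $i+2\dim\supp\cH^i\leq a+2\nu$. Since
$\Hb$ is finite over $\PP^n$, this proves \eqref{eq:goal}. \qed

\section{Counting covers}\label{sec:counting}

We deduce Theorems~\ref{thm:main} and \ref{thm:maroni} from an estimate that is
uniform in $q$.

\begin{theorem}\label{thm:count}
There are constants $p_0,g_0,C,\eta>0$, depending only on $d$, such that for
$g\geq g_0$ and every $\FF_q$ of characteristic at least $p_0$,
\[
 \sum_{\vec e}\bigl|N_g(\vec e)-\mu_g(\vec e)N_g\bigr|\leq C^bq^{(1-\eta)b}.
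\]
\end{theorem}

Put $m=\lfloor\epsilon b\rfloor$, with $\epsilon$ small and $b$ large. If
$u(\vec e)\leq m$, then $e_r-e_1\leq m+1$, so we may assume $e_1>m$. Write the
branch divisor of any smooth cover as $D+\Delta$, where $D$ consists of the
points of multiplicity one. The covers with $\deg\Delta>2m$ have at most $b-m$
branch points. They therefore form a family of dimension at most $b-m$, and
there are at most $C^bq^{b-m}$ of them over $\FF_q$.

\begin{lemma}\label{lem:Sd}
A smooth cover with $u(\vec e)\leq m$ and $\deg\Delta\leq2m$ is an $S_d$-cover.
\end{lemma}
\begin{proof}
The monodromy group contains a transposition, so it is enough to show that it is
primitive. The Tschirnhausen bundle of an intermediate cover is a summand of
$\cO(\vec e)$, so its branch divisor has degree at least $2e_1>2m$. Twice this
divisor is contained in $D+\Delta$, hence in $\Delta$. This is a contradiction.
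\end{proof}

\subsection{Comparing neighboring splitting types}
Let $\Alg(\vec e)$ be the number of algebra structures on
$\cO\oplus\cO(\vec e)^\vee$ over $\FF_q$, with the given unit and trace zero
part, that define a smooth cover.

\begin{proposition}\label{prop:neighbors}
If $0<u(\vec e)\leq m$, and $\vec e\,'$ is as in Section~\ref{sec:hecke}, then
\[
 |\Alg(\vec e)-\Alg(\vec e\,')|\leq C^bq^{\,b-m/2+r^2+u(\vec e)}.
\]
\end{proposition}
\begin{proof}
Let $Y=\cH_{d,g}\times_{\Bun}\AA^1$ be the variety of pairs consisting of $t$
and a smooth algebra structure on $\cO\oplus\gamma(t)$. A nontrivial additive
character sums to $-1$ over $t\neq0$. So $\Alg(\vec e)-\Alg(\vec e\,')$ is the
trace of Frobenius on
\[
 H^*_c(Y_{\Bbbk},\cL)=H^*_c(\cH_{d,g,\Bbbk},\Tsch^*\cF).
\]
Stratify $\cH_{d,g}$ by $\deg\Delta$. The strata with $\deg\Delta>2m$ contribute
in degrees at most $2b-2m+c$. Any other stratum maps to a space of divisors
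$\Delta$ of dimension at most $b-n$. By Lemma~\ref{lem:Sd} and
Theorem~\ref{thm:vanishing}, the fibers contribute in degrees at most $2n+c-m$.
Hence the cohomology vanishes above degree $2b+c-m$. By Deligne's theorem on
weights, it remains to bound its total dimension by $C^b$.

We use the following consequence of \cite[Theorem~12]{Katz}. If a variety in
$\AA^{O(b)}$ is defined by $O(b)$ equations of degree $O(1)$, then its compactly
supported cohomology with coefficients in the Artin--Schreier sheaf of a
coordinate has total dimension at most $C^b$.

On each of the two standard charts of $\PP^1$, an algebra structure is given by
$O(1)$ polynomials of degree $O(b)$. The algebra axioms and the gluing of the
charts are $O(b)$ equations of degree $O(1)$ in their coefficients and $t$. By
the Jacobian criterion, being singular above a point is a universal closed
condition on the values and first derivatives of these polynomials. So
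smoothness on a chart says that certain polynomials $P_1(z),\dots,P_s(z)$ have
no common zero. Here $s=O(1)$, the degrees in $z$ are $O(b)$, and the
coefficients have degree $O(1)$ in our variables.

Stratify according to the largest degree $l$ of the $P_i$ and the first index
attaining it. If $l=0$ there is no further condition. If $l>0$, adjoin the
coefficients of polynomials $Q_i$ of degree less than $l$ with $\sum Q_iP_i=1$.
A solution exists exactly when the $P_i$ have no common zero. In that case
$(Q_i)\mapsto\sum Q_iP_i$ surjects onto the polynomials of degree less than
$2l$. So we obtain an affine space bundle over the stratum, with the same total
Betti number. Katz's bound applies to each of the resulting $O(b^2)$ varieties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
Let $\vec e_0$ be the balanced tuple. The size of $\Aut\cO(\vec e)$ is within a
constant factor of $q^{r^2+u(\vec e)}$. Suppose $u(\vec e)\leq m$. The quotient
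$\Alg(\vec e)/|\Aut\cO(\vec e)|$ counts the covers with invariants $\vec e$,
weighted by automorphisms. By Lemma~\ref{lem:Sd} it differs from $N_g(\vec e)$
by at most $C^bq^{b-m}$. At most $m$ steps $\vec e\mapsto\vec e\,'$ lead to
$\vec e_0$, so Proposition~\ref{prop:neighbors} gives
\begin{equation}\label{eq:near}
 \left|N_g(\vec e)-\frac{\Alg(\vec e_0)}{|\Aut\cO(\vec e)|}\right|\leq C^bq^{b-m/2}.
\end{equation}

Now suppose $u(\vec e)>m$, and put $h=\lfloor m/3r^3\rfloor$. Then
$e_r-e_1>3rh$. The covers with more than $h$ nonsimple branch points form a
family of dimension at most $b-h$. Apply Proposition~\ref{prop:free} to the
others, with the nonsimple points held fixed. We find that the $S_d$-covers in
$\cM(\vec e)$ form a family of dimension at most $b-h$. Smoothness and full
monodromy are open conditions. So these covers give an open subset of the
variety of all algebra structures on $\cO\oplus\cO(\vec e)^\vee$, of dimension
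at most $b-h+r^2+u(\vec e)$. Its closure is a union of irreducible components,
of total degree at most $C^b$ by B\'ezout's theorem. Hence
$N_g(\vec e)\leq C^bq^{b-h}$. At most $b^r$ tuples arise from covers.

We also have $\Alg(\vec e_0)\leq C^bq^{b+r^2}$, and there are $O((u+1)^r)$
tuples with $u(\vec e)=u$. So the sum of $\Alg(\vec e_0)/|\Aut\cO(\vec e)|$ over
$u(\vec e)>m$ is at most $C^bq^{b-m}$. Thus the sum of the left side of
\eqref{eq:near} over all $\vec e$ is at most $C^bq^{b-h}$. The measure
$N_g(\cdot)$ is therefore this close to a multiple of $\mu_g$. Comparing total
masses, we may take that multiple to be $N_g\mu_g$, at the cost of a factor of
$2$. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:maroni}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $q$ is prime to $d!$ and large in terms of $d$. The asymptotic formula
of Landesman--Levy \cite[Theorem~1.2.4 and Remark~1.2.6]{LL} implies that
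$N_g\gg q^b$ for all sufficiently large $g$. Enlarge $p_0$ so that their theorem
applies and $C\leq p_0^{\eta/2}$. Then divide the inequality of
Theorem~\ref{thm:count} by $N_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maroni}]
Fix $g\geq g_0$, a tuple with $u(\vec e)<\min\{m,\eta b\}$, and a prime
$p\geq p_0$. Let $q\to\infty$ through powers of $p$. Simply branched covers are
dense in $\cH_{d,g}$ and form a geometrically irreducible variety \cite{Fulton},
so $N_g\sim q^b$. Also $\mu_g(\vec e)\sim q^{-u(\vec e)}$. By
Theorem~\ref{thm:count},
\[
 N_g(\vec e)\sim q^{\,b-u(\vec e)}.
\]
Since $\Bun$ is smooth, every component of $\cM(\vec e)$ has dimension at least
$b-u(\vec e)$. By Lemma~\ref{lem:Sd}, its general member is an $S_d$-cover. The
Lang--Weil estimate now shows that $\cM(\vec e)$ has exactly one geometric
component, of dimension $b-u(\vec e)$. This holds in all large characteristics,
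and $\cM(\vec e)$ is of finite type over $\ZZ[1/d!]$. It therefore holds over
$\CC$.
\end{proof}

\end{document}
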